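\documentclass[onecolumn,prl]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\epsilon}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Fluctuations of a Facet Edge Formed by Bound Ledges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ledge bordering a crystal facet is expected to fluctuate as the Airy process, with an amplitude fixed by the macroscopic shape whenever the forces have short range. Such forces, however, may bind ledges into bunches. We study the terrace-ledge-kink model with volume constraint and any finite range interaction whose preferred bunch size $n$ is finite and stable. We prove that the top ledges converge to the Airy line ensemble, $n$ ledges to each line, and we determine the Pokrovsky-Talapov coefficient. The variance of the border ledge is $n^{4/3}$ times the conjectured one. Every $n$ occurs for an open set of interactions.
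\end{abstract}

\maketitle

The rounded part of an equilibrium crystal is a staircase of atomic ledges which thins out towards a facet. At a small distance $r$ from the facet edge the ledge density is $\gamma_{PT}\sqrt r$, with $\gamma_{PT}$ the Pokrovsky-Talapov coefficient \cite{PT}. Ferrari, Pr\"ahofer, and Spohn \cite{FPS} studied the position $b(t)$ of the last ledge, $t$ being the coordinate along the edge. For two free fermion models they obtained the case $n=1$ of the scaling form
\begin{equation}\label{form}
\text{Var}\big(b(t)-b(0)\big)\cong(\pi\gamma_{PT}/n)^{-4/3}\,
g\big((\pi\gamma_{PT}/n)^{4/3}\sigma^2t/2\big).
\end{equation}
Here $g$ is the variance of the increments of the Airy process \cite{PS} and $\sigma^2$ is the local wandering coefficient. Their main claim is that (\ref{form}), with $n=1$, holds for all surface models with short range interactions.

Airy statistics has since been proved for many determinantal models, in particular for lozenge tilings of a large class of polygons \cite{AH}. St\'ephan \cite{St} argued, with numerical support, that it survives interactions because the edge is dilute. Recently Liao \cite{Li} proved convergence to the Airy line ensemble for alternating sign matrices, and Liao and Zhang \cite{LZ} did so for the domain-wall six-vertex model with $c\geq\max(a,b)$. These proofs start from exact formulas, and in all these models the ledges stay apart.

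Real ledges may attract at short distances, and steps of multiple height are observed on Si(113) \cite{SYIW}. Shenoy, Zhang, and Saam \cite{SZS} explained them as bound states of $n$ ledges, using numerical and perturbative methods for a contact attraction competing with an elastic repulsion. Akutsu \cite{Ak} took a Pokrovsky-Talapov free energy for such merged steps as a phenomenological input. We will derive this picture from the microscopic model, for finite range forces of any strength and without integrability, and carry it through to the fluctuations. Our main result is (\ref{form}) with $n$ the number of ledges in a bunch. Thus the function $g$ persists when ledges bind, but the amplitude claimed in \cite{FPS} is wrong for an open set of short range interactions.

We work with the terrace-ledge-kink (TLK) model. The ledges have positions $x_1(t)>x_2(t)>\ldots$ in $\mathbb Z$, with gaps $d_i=x_i-x_{i+1}$ and occupation variables $\eta_j$, and $b=x_1$. We write $x\sim x'$ if two configurations differ by the hop of one ledge to an empty neighboring site, and set $(A\Phi)(x)=\sum_{x'\sim x}\Phi(x')$. The interaction is
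\begin{equation}\label{U}
U=\sum_j u(\eta_j,\ldots,\eta_{j+R}),
\end{equation}
where $R\geq1$ and $u$ is any real function with $u(0,\ldots,0)=0$. The transfer matrix of $N$ ledges on $\mathbb Z$ is generated by $-A+U$. Let $E_N$ be the bottom of its spectrum. Following \cite{SZS}, the \emph{bunch size} $n$ is the smallest minimizer of $E_N/N$. We assume that a minimizer exists and put
\[
\mu=E_n/n,\qquad K_N=-A+U-\mu N,\qquad \ell_j=x_j-x_{j+n},\qquad W_r=\sum_j\one(\ell_j\leq r).
\]
Then $K_N\geq0$. We call $u$ \emph{stable} if for every $r$ there is a $\delta>0$ such that $K_N\geq\delta W_r$ for all $N$. Since $W_r$ is itself of the form (\ref{U}), this only says that a weak extra attraction among $n+1$ ledges does not change the bunch size. A single bunch of momentum $p$ has, as shown below, the energy $Dp^2+O(p^4)$ above $E_n$, with $D>0$.

The volume constraint is imposed as in \cite{FPS}. Let $\Omega$ be the set of configurations which are empty for $j\gg0$ and densely packed for $j\ll0$. On $\Omega$ we subtract $u(1,\ldots,1)$ from each term with $j\leq0$ in (\ref{U}), and we define
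\[
H=-A+U-\mu q+\lambda^{-1}V,\qquad q=\sum_j\big(\eta_j-\one(j\leq0)\big),\qquad V=\sum_jj\big(\eta_j-\one(j\leq0)\big).
\]
The configurations with $q=0$ are partitions of size $V$. Both $|U|$ and the number of possible hops are $O(1+\sqrt V)$. Hence in this sector $H$ is essentially self-adjoint on finitely supported functions, has compact resolvent, and has a unique positive ground state. The other sectors are its translates, with the energy shifted by $(u(1,\ldots,1)-\mu)q+q(q+1)/2\lambda$. Choosing $q$ therefore only fixes the origin. We choose it to minimize the energy, and denote the ground state by $\Psi$ and its energy by $E_*$. Thus $H\geq E_*$ on all of $\ell^2(\Omega)$. The ledges form the stationary reversible Markov process with distribution $\Psi^2$ and jump rates $\Psi(x')/\Psi(x)$. We use the scaled variables
\[
\eps=(n/D\lambda)^{1/3},\qquad y_i=\eps x_i,\qquad \sH=(H-E_*)/D\eps^2 .
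\]

To describe the limit let $h=-d^2/dy^2+y$ and $P_-=\one(h<0)$. The operator $h$ is essentially self-adjoint on $C_c^\infty(\mathbb R)$ and has no eigenvalues. The operators $K^{\rm Ai}_t=e^{th}P_-$ for $t\geq0$ and $K^{\rm Ai}_t=-e^{th}(1-P_-)$ for $t<0$ have continuous kernels. The Airy line ensemble $\mathcal A_1>\mathcal A_2>\ldots$ consists of continuous lines whose points at finitely many times are determinantal with kernel $K^{\rm Ai}_{t-t'}$ \cite{PS,CH}. Its top line is the Airy process. We will prove the following three statements.

\smallskip
\noindent\textbf{(A)} \emph{Let $u$ be stable with bunch size $n$. As $\lambda\to\infty$,
\begin{equation}\label{main}
\eps\,x_i(t/D\eps^2)\longrightarrow\mathcal A_{\lceil i/n\rceil}(t)
\end{equation}
in distribution, jointly in $i$ and uniformly on bounded intervals of $t$. Moreover ${\rm Prob}(|y_1|>s)\leq Ce^{-s}$ uniformly for large $\lambda$, so that all joint moments of the border ledge converge.}

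\smallskip
\noindent\textbf{(B)} \emph{Let $e(\rho)$ be the surface free energy at slope $\rho$, that is, the ground state energy per site of $-A+U$ at density $\rho$ in the thermodynamic limit. Under the same assumption, as $\rho\to0$,}
\begin{equation}\label{free}
e(\rho)=\mu\rho+\frac{\pi^2D}{3n^3}\,\rho^3+o(\rho^3).
\end{equation}

\noindent\textbf{(C)} \emph{For given $R$ and $n$ the stable $u$ form an open set. Every interaction of finite bunch size becomes stable upon adding $\delta W_r$, with a suitable $r$ and arbitrarily small $\delta>0$. For every $n\geq2$ the pair interaction
\begin{equation}\label{pair}
U=-J\sum_j\eta_j\eta_{j+1}+2J\sum_j\sum_{m=n}^R\eta_j\eta_{j+m}
\end{equation}
is stable with bunch size $n$, provided $J\geq J_0(n)$ and $R\geq R_0(n,J)$.}

\smallskip
The proof has nine steps. Steps {\it (i)}--{\it (iii)} give a Hardy inequality which is uniform in the number of ledges, and {\it (iv)} deduces (C). In {\it (v)}--{\it (viii)} we show that near the edge the bunches are created and annihilated as free fermions, which gives (A). Step {\it (ix)} proves (B).

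Operator inequalities are meant as quadratic forms, and $\eps$ is small. The constants $c,C>0$ do not depend on $\eps$, on $N$, or on ledge labels, and $C_n$ depends on $n$ only. For a set $B$ of consecutive ledges, $K_B$ denotes $K_{|B|}$ acting on these ledges with all others frozen. Functions are extended by zero where the order is violated, so $K_B$ inherits the lower bounds for $K_{|B|}$. The ledges $n(a-1)+1,\ldots,na$ form the \emph{block} $X_a$, with operator $K^{(a)}$. The interaction across the gap $s$ is $I_s=U(x)-U(x_1,\ldots,x_s)-U(x_{s+1},\ldots)$, and $|I_s|\leq C\one(d_s\leq R)$.

\medskip
{\it (i)} We will repeatedly cut the array of ledges at a large gap. Let $X$ be any of the above Hamiltonians. If $\chi_\tau\geq0$ and $\sum_\tau\chi_\tau^2=1$, comparison of matrix elements gives the IMS localization bound \cite{CFKS}
\begin{equation}\label{ims}
\pm\Big(\sum_\tau\chi_\tau X\chi_\tau-X\Big)\leq\frac12\sum_{x'\sim x}\sum_\tau\big(\chi_\tau(x)-\chi_\tau(x')\big)^2 .
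\end{equation}
We call the function of $x$ on the right the cost of the partition. The cost of a product of partitions is at most the sum of their costs. For a single bounded real function $\zeta$ one has
\begin{equation}\label{ims1}
\la\zeta\Phi,X\zeta\Phi\ra={\rm Re}\la\zeta\Phi,\zeta X\Phi\ra+\frac12\sum_x\sum_{x'\sim x}\big(\zeta(x)-\zeta(x')\big)^2\,\overline{\Phi(x)}\Phi(x').
\end{equation}

Given at most $n$ consecutive gaps $d_s$ with sum $\ell$, let $\chi_s$ be proportional to $(d_s/\ell-1/2n)_+$, normalized by $\sum_s\chi_s^2=1$. This is possible since the largest gap is at least $\ell/n$. On the support of $\chi_s$ one has $d_s>\ell/2n$. A hop changes $d_s/\ell$ by $O(1/\ell)$, so the cost is at most $C_n\ell^{-2}$. If $\ell\geq6n$ and only one gap is $\geq\ell/4n$, then no hop changes the $\chi_s$ and the cost vanishes. For the \emph{window} $j$, made of the gaps $j\leq s<j+n$, we write $\chi_{j,s}$. We let $Z_j$ be the indicator that at least two gaps of this window are $\geq\ell_j/4n$, and put $Z=\sum_jZ_j$ and $S=\sum_j\ell_j^{-2}$.

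\medskip
{\it (ii)} Next consider a single bunch. In this step and the next, up to (\ref{key}), we set $\mu=E_n/n$ and assume only that $E_m-\mu m\geq\Delta>0$ for $1\leq m<n$. A configuration $z$ of $n$ ledges is given by $z_1$ and its shape $\xi$, the vector of its gaps, and $|\xi|=z_1-z_n$. Define $k(p)$ by $K_n(e^{ipz_1}\phi(\xi))=e^{ipz_1}(k(p)\phi)(\xi)$. For $n=1$ there is only one shape and $k(p)=2-2\cos p$.

For $n\geq2$, cutting one of the $n-1$ gaps gives $K_n\geq2\Delta-C|\xi|^{-2}$. Hence $k(p)\geq\Delta$ on functions supported in $|\xi|>\xi_0$, for some $\xi_0$. This subspace has finite codimension, so the spectrum below $\Delta$ is discrete. Phases in the hopping cannot lower the ground state energy, so the spectrum of $k(0)$ starts at $0$. By Perron-Frobenius $0$ is a simple eigenvalue, with a normalized eigenvector $\varphi>0$ and a gap $\kappa>0$. Analytic perturbation theory and $k(-p)=\overline{k(p)}$ give the eigenvalue $Dp^2+O(p^4)$ and the eigenvector $\varphi+p\varphi_1+p^2\varphi_2+\ldots$\,.

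If $\phi\in\ell^2$ and $k(0)\phi$ decays exponentially, so does $\phi$. This is Agmon's argument \cite{Ag}: insert $\zeta=\one(|\xi|>\xi_0)e^{c\min(|\xi|,T)}$ in (\ref{ims1}), with $c$ small, and let $T\to\infty$. It applies successively to $\varphi,\varphi_1,\varphi_2$.

Decompose $\Phi(z)=\psi(z_1)\varphi(\xi)+\Phi^\perp(z)$, with $\Phi^\perp$ orthogonal to $\varphi$ for each $z_1$. We claim that, with $\nabla$ the lattice gradient in $z_1$ at fixed shape,
\begin{equation}\label{coer}
\|\nabla\psi\|^2+\|\Phi^\perp\|^2\leq C\la\Phi,K_n\Phi\ra .
\end{equation}
Indeed, $K_n\varphi=0$ holds pointwise. This implies $\varphi(z')\leq\|K_n\|\varphi(z)$ for $z\sim z'$, and
\[
\la\Phi,K_n\Phi\ra=\frac12\sum_z\sum_{z'\sim z}\varphi(z)\varphi(z')\,\Big|\frac{\Phi(z)}{\varphi(z)}-\frac{\Phi(z')}{\varphi(z')}\Big|^2 .
\]
Moving the ledges up one after the other translates $z$ in $n$ hops, and each hop lies on at most one such path. By Cauchy-Schwarz, $\|\nabla\Phi\|^2\leq C\la\Phi,K_n\Phi\ra$. This bounds $\nabla\psi$. It also gives $k(p)\geq cp^2$ for $|p|\leq\pi$, whence $D>0$. An elementary change of shape at fixed $z_1$ is a hop, followed by a translation if the first ledge has moved. In the same way, therefore, $\kappa\|\Phi^\perp\|^2\leq\la\Phi,k(0)\Phi\ra\leq C\la\Phi,K_n\Phi\ra$, and (\ref{coer}) follows.

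Now let the bunch $B$ have a frozen neighbor above it, across a gap $d$. Then $\psi=0$ for $d\leq0$, and Hardy's inequality gives $\sum|\psi|^2d^{-2}\leq4\|\nabla\psi\|^2$. From (\ref{coer}) and the decay of $\varphi$,
\begin{equation}\label{hardy}
K_B\geq c\,\min\big(1,(1+|\xi|)^2d^{-2}\big).
\end{equation}
For a neighbor below one uses $z_n$ in place of $z_1$. The constants in (\ref{coer}) and (\ref{hardy}) depend only on $n$, $\Delta$, $\xi_0$, a lower bound for $\kappa$, and an upper bound for $\|K_n\|$.

For $f\in C_c^\infty(\mathbb R)$ we will use the wave packet
\begin{equation}\label{packet}
F(z)=\sqrt\eps\,\big(f(\eps z_1)\varphi(\xi)-i\eps f'(\eps z_1)\varphi_1(\xi)-\eps^2f''(\eps z_1)\varphi_2(\xi)\big).
\end{equation}
For $f\in L^2(\mathbb R)$ let $(\iota f)(z)=\eps^{-1/2}\varphi(\xi)\int_{\eps z_1}^{\eps(z_1+1)}f$. The map $\iota$ is a contraction and $\la\iota f_1,\iota f_2\ra\to\la f_1,f_2\ra$ as $\eps\to0$. By Taylor's formula, in the $\ell^2$ norm,
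\begin{equation}\label{taylor}
F=\iota f+O(\eps),\qquad K_nF=-D\eps^2\iota f''+O(\eps^3),\qquad
\widetilde F:=\Big(K_n+\lambda^{-1}\sum_lz_l\Big)F=D\eps^2\iota hf+O(\eps^3).
\end{equation}

\medskip
{\it (iii)} We turn to $N>n$ ledges and cut in all windows at once, using $\chi_\tau=\prod_j\chi_{j,s_j}$ with $\tau=(s_j)$. The cuts $s_j$ divide the ledges into clusters $B$ of size at most $n$. Let $K_\tau=\sum_BK_B$, and let $I_\tau$ be the interaction between the clusters. For $r\geq6n$, (\ref{ims}) gives
\begin{equation}\label{cut}
K_N\geq\sum_\tau\chi_\tau(K_\tau+I_\tau)\chi_\tau-C_nW_r-C_nr^{-2}Z .
\end{equation}
The clusters can pay for the last term, because
\begin{equation}\label{clusters}
K_\tau\geq c\,(S+Z).
\end{equation}
To see this, fix a window $j$ and consider the two clusters adjacent to its cut $s=s_j$. Each obeys either $K_B\geq\Delta$, if $|B|<n$, or (\ref{hardy}) with $d=d_s\leq\ell_j$. Either bound dominates $c\,\ell_j^{-2}$. If $Z_j=1$, there is a gap $d_{s'}\geq d_s/4n$ with $0<|s'-s|<n$. The cluster on that side of $s$ either has fewer than $n$ ledges or contains this gap. In both cases its lower bound is at least a positive constant. Each cluster is used by at most $2n$ windows, so (\ref{clusters}) follows.

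On the support of $\chi_\tau$, a cut with $d_{s_j}\leq R$ has $\ell_j\leq2nR$. Thus $I_\tau\geq-CW_r$ there, for $r\geq2nR$. Fixing $r$ and then $G$ large, we obtain $K_N+GW_r\geq\frac12\sum_\tau\chi_\tau K_\tau\chi_\tau$. Furthermore $K^{(a)}\leq CK_\tau$ for each block. Indeed, if all clusters have size $n$ the block is one of them, and otherwise $K_\tau\geq\Delta$ while $K^{(a)}\leq\|K_n\|$. Applying (\ref{ims}) to $K^{(a)}$ we arrive at
\begin{equation}\label{key}
K_N+GW_r\geq c\,\big(S+Z+K^{(a)}\big).
\end{equation}
Here $a$ is any one block, and $K^{(a)}$ may be omitted. If $n$ does not divide $N$, some cluster is small and the left side is also $\geq c$. For $N\leq n$ these bounds are trivial. If $u$ is stable, $GW_r\leq CK_N$, and so
\begin{equation}\label{stable}
K_N\geq c\,\big(S+K^{(a)}\big),\qquad\text{and}\qquad K_N\geq c\quad\text{if } n\nmid N .
\end{equation}
Conversely, if $K_N\geq cS$ for all $N$, then $u$ is stable with bunch size $n$, since $W_r\leq r^2S$.

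\medskip
{\it (iv)} We can now prove (C). If the bunch size is $n$, then $K_N\geq0$ and $K_N+\delta W_r\geq\min(1,\delta/G)(K_N+GW_r)$. By (\ref{key}), $U+\delta W_r$ is stable.

For the interaction (\ref{pair}) one has $E_n\leq-J(n-1)$ and $E_m\geq-J(m-1)-2m$. So we may take $\Delta=J/n-2n$. On functions which vanish on the densely packed shape, $K_n\geq J-2n$. Hence $\xi_0=n-1$ is admissible and $\kappa\geq J-2n$. Also $\|K_n\|\leq C_nJ$. The constant in (\ref{clusters}) is therefore independent of $R$. Let $R\geq6n$. A window with $\ell_j\leq R$ contributes $2J$ to $I_\tau$, because the ledges $j$ and $j+n$ lie in different clusters. The only negative contributions are $-J$ for each cut with $d_{s_j}=1$, and such a cut has $\ell_j\leq2n$. So $I_\tau\geq JW_R$ on the support of $\chi_\tau$. With $r=R$, (\ref{cut}) becomes
\[
K_N\geq c\,(S+Z)-C_nR^{-2}Z+(J-C_n)W_R .
\]
Choosing first $J$ and then $R$ large gives $K_N\geq cS$.

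For openness let $u$ be stable and let $u'$ be close to it, with operators $K'_N$ defined using $E_n'/n$. The quantities $\Delta,\xi_0,\kappa$ can be chosen locally uniformly, so (\ref{key}) holds for $K_N'$ with fixed $r,G,c$. Put
\begin{equation}\label{log}
\omega_\nu(\ell)=\tfrac\pi2\min\big(1,\log_+(\ell/\nu)/\log\nu\big).
\end{equation}
In the window $j$ use the partition $\cos\omega_\nu(\ell_j)$, meaning no cut, and $\chi_{j,s}\sin\omega_\nu(\ell_j)$, meaning a cut at $s$. For large $\nu$ the total cost is at most $C(\log\nu)^{-2}(S+Z)$, and all cut gaps exceed $\max(R,r)$. Thus $U'$ and $W_r$ are sums over the clusters.

Choose $\delta$, independent of $\nu$, and $\delta'$ such that $K_N\geq\delta W_r+\delta'W_{\nu^2}$ for all $N$. In a cluster with $|B|>n$ all windows have $\ell_j\leq\nu^2$, so $W_{\nu^2}(B)\geq|B|/(n+1)$. Since $\|K'_B-K_B\|\leq C|B|\,\|u'-u\|_\infty$, we get $K'_B\geq\delta W_r(B)$ on the support of the cutoff once $u'$ is close enough. For $|B|\leq n$ this inequality is trivial. Altogether, by (\ref{key}),
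\[
K'_N\geq\delta W_r-C(\log\nu)^{-2}\,(K'_N+GW_r).
\]
Fix $\nu$ large and then take $u'$ close to $u$. Then $K'_N\geq cW_r$, and (\ref{key}) gives $K_N'\geq cS$. This completes (C).

\medskip
{\it (v)} From now on $u$ is stable, and we return to the volume constraint. We first locate the top ledges at low energy. Let $\Pi_E=\one(\sH\leq E)$. Consider a function $Y$ of the configuration which is changed by at most four of the possible hops, and by at most $\eps$. We use two facts about such functions.

First, suppose that $\sH\geq cs-C$ on functions supported in $\{Y>s\}$, for every $s$. Localizing $Y$ to intervals of length $2$ costs $C\eps^2$ in (\ref{ims}). Hence $Y\leq C(1+\sH)$.

Second, suppose that $\sH\geq\Lambda>0$ on functions supported in $\{Y>s-1\}$. Apply (\ref{ims1}) with $\zeta=\min(1,(Y-s+1)_+)$ and $\Phi=\Pi_E\Phi$. Since $\sH\Phi$ also lies in the range of $\Pi_E$,
\begin{equation}\label{iter}
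\|\one(Y>s)\Pi_E\|^2\leq\Lambda^{-1}(E+C)\,\|\one(Y>s-2)\Pi_E\|^2 .
\end{equation}

On $\{d_i>R+m\}$ we may shift the top $i$ ledges down by $m$. This preserves the hopping and $U$, and lowers $V$ by $im$. Hence $H-E_*\geq m/\lambda$ on functions supported there. On $\{y_1<-s\}$ we may add a bunch inside $\eps^{-1}[-s+1,-s+3]$, in a normalized packet (\ref{packet}) truncated to $|\xi|\leq1/\eps$. Its energy is at most $D\eps^2(C-s)$. The total energy is still at least $E_*$, so $\sH\geq s-C$ there. With $y^\pm=\max(\pm y,0)$, the first fact gives
\begin{equation}\label{gaps}
\eps d_i\leq C(1+\sH),\qquad y_m^-\leq y_1^-+\sum_{i<m}\eps d_i\leq Cm\,(1+\sH).
\end{equation}

Next cut in the single window $i$. The ledges below the cut form a configuration in $\Omega$ and have energy at least $E_*$. The cost and the interaction across the cut are at most $C_1\ell_i^{-2}$. For $na<i$ the $\chi_{i,s}$ commute with $K^{(a)}$. Therefore (\ref{stable}) gives
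\[
H-E_*\geq c_1\Big(\sum_{j\leq i-n}\ell_j^{-2}+K^{(a)}\Big)-C_1\ell_i^{-2}+\lambda^{-1}\sum_s\chi_{i,s}^2\sum_{l\leq s}x_l .
\]
Average over $i\geq m$ with the weights $(1-w)w^{i-m}$, where $w<1$ satisfies $c_1w^n\geq C_1(1-w)$. For $j\geq m$ the coefficient of $\ell_j^{-2}$ is then $w^{j-m}(c_1w^n-C_1(1-w))\geq0$. In the last term we write
\[
\sum_{l\leq s}y_l=s\,y_m+\sum_{l<m}l\,\eps d_l-\sum_{m\leq l<s}(s-l)\,\eps d_l .
\]
Since $s<i+n$, the last sum is at most $C(i+n-m)^2(1+\sH)$ by (\ref{gaps}). We conclude that, for $na<m$,
\begin{equation}\label{master}
\eps^{-2}\Big(\sum_{j\leq m-n}\ell_j^{-2}+K^{(a)}\Big)+\sum_{l<m}l\,\eps d_l+y_m^+\leq C\,(1+\sH+m\,y_m^-).
\end{equation}
Without $K^{(a)}$ this holds for all $m\geq1$. Taking $m=1$ and $m=na+1$,
\begin{equation}\label{apriori}
|y_1|\leq C(1+\sH),\qquad K^{(a)}\leq Ca^2\eps^2(1+\sH).
\end{equation}
By (\ref{iter}), the first inequality yields the exponential tail asserted in (A).

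Finally, $n\sum_{l<m}l\,d_l\geq\sum_{j\leq m-n}j\ell_j$ and $(\eps\ell_j)^{-2}+j\eps\ell_j\geq j^{2/3}$. So on functions supported in $\{y_m>-L\}$, (\ref{master}) gives $\sH\geq cm^{5/3}-CLm-C$, which exceeds $m$ for large $m$. Iterating (\ref{iter}), for all $k,L,E$,
\begin{equation}\label{tail}
\|\one(y_m>-L)\Pi_E\|\leq C_{k,L,E}\,m^{-k}.
\end{equation}

\medskip
{\it (vi)} We now treat the blocks as fermions with an internal degree of freedom, in the spirit of Girardeau's mapping \cite{Gi}. Consider all sets $\mathbf Y$ of $n$-ledge configurations which differ in finitely many elements from the set of blocks of some $x\in\Omega$. Let $\mathcal F$ be the $\ell^2$ space over these sets. Define
\[
(a^\dagger(F)\Xi)(\mathbf Y)=\sum_{z\in\mathbf Y}(-1)^{\#\{z'\in\mathbf Y:\,z'>z\}}F(z)\,\Xi(\mathbf Y\setminus z),
\]
using the lexicographic order. These operators and their adjoints $a(F)$ satisfy the canonical anticommutation relations and have norm $\|F\|$. The physical space $\ell^2(\Omega)$ is spanned by the sets whose intervals $[z_n,z_1]$ do not overlap. Let $P$ be the projection onto it. Note that $a(F)$ leaves this space invariant.

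Take $F$ as in (\ref{packet}), with $f$ supported in $(-L+1,L-1)$, and let $\beta(F)=Pa^\dagger(F)P$. Then
\[
(\beta(F)\Xi)(x)=\sum_a(-1)^{a-1}\Theta_a(x),\qquad \Theta_a(x)=F(X_a)\,\Xi(x\setminus X_a).
\]
Compare $H\beta(F)$ with $\beta(F)H+\beta(\widetilde F)$. The latter lacks the interaction of the new block with the others. This is
\[
U(x)-U(X_a)-U(x\setminus X_a)=I_{n(a-1)}+I_{na}+I'_a,\qquad I_0=0,
\]
where $I_a'$ is bounded and vanishes unless $a\geq2$ and $x_{n(a-1)}-x_{na+1}\leq R$. The latter also contains the forbidden hops, after which the new block shares a site with a neighboring one. Let $\mathcal C_a(x)$ consist of the two outcomes of a forbidden hop across the gap $na$ if $d_{na}=1$, and be empty otherwise. Collecting the terms which belong to the same gap gives the exact identity
\begin{gather}
H\beta(F)-\beta(F)H=\beta(\widetilde F)+\sum_a(-1)^{a-1}\mathcal E_a,\label{comm}\\
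(\mathcal E_a\Xi)(x)=I_{na}\,(\Theta_a-\Theta_{a+1})(x)+\sum_{x'\in\mathcal C_a(x)}(\Theta_a-\Theta_{a+1})(x')+I'_a\,\Theta_a(x).\nonumber
\end{gather}

The error is small because two neighboring blocks enter antisymmetrically. Freeze all other blocks and let $\phi$ be $\Xi$ as a function of its $a$-th block. Then $\Theta_a-\Theta_{a+1}=F(z)\phi(z')-F(z')\phi(z)$, and
\begin{equation}\label{two}
\sum_{0\leq z_n-z_1'\leq R}|F(z)\phi(z')-F(z')\phi(z)|^2\leq C\eps\,\la\phi,(K_n+\eps^2)\phi\ra .
\end{equation}
To verify this write $\phi=\psi\varphi+\phi^\perp$. Given one of $z,z'$ and the shape of the other, there are $R+1$ terms, and $|F|\leq C\sqrt\eps\,e^{-c|\xi|}$. So $\phi^\perp$ contributes at most $C\eps\|\phi^\perp\|^2$, and $\varphi_1,\varphi_2$ contribute at most $C\eps^3\|\phi\|^2$. What remains is
\[
\eps\,\varphi(\xi)^2\varphi(\xi')^2\,|f(\eps z_1)\psi(z_1')-f(\eps z_1')\psi(z_1)|^2,\qquad |\xi|\leq z_1-z_1'\leq|\xi|+R .
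\]
At fixed shapes the last factor sums to at most $C(R+|\xi|)^2(\|\nabla\psi\|^2+\eps^2\|\psi\|^2)$. Now (\ref{coer}) gives (\ref{two}).

The term with $I_a'$ has squared norm at most $C\eps\la\Xi,\one(d_{n(a-1)}\leq R)\Xi\ra$, and $\mathcal E_a\Xi$ is supported in $\{d_{na}\leq R\}$. By (\ref{hardy}) both indicators are bounded by $CK^{(a)}$. With $\|\Phi\|_+^2=\la\Phi,(1+\sH)\Phi\ra$, (\ref{apriori}) thus implies
\[
|\la\Phi,\mathcal E_a\Xi\ra|\leq Ca^2\eps^{5/2}\,\|\Phi\|_+\|\Xi\|_+ .
\]
We use this for $a\leq M=\lceil\eps^{-1/12}\rceil$, where the prefactors sum to $O(\eps^{9/4})$. The part $a>M$ of (\ref{comm}) has row and column sums, hence norm, at most $C/\eps$. This is because at most $C/\eps$ blocks of $x$ lie in the support of $F$, and $\sum_z|F(z)|\leq C/\eps$. Its matrix elements vanish unless both configurations have $y_M>-L$. By (\ref{tail}) it is smaller than any power of $\eps$ when multiplied by $\Pi_E$ on either side. With (\ref{taylor}) we obtain
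\begin{equation}\label{almost}
\big|\big\la\Phi,\big([\sH,\beta(F)]-\beta(\iota hf)\big)\Xi\big\ra\big|\leq C_{f,E}\,\eps^{1/4}\|\Phi\|_+\|\Xi\|_+
\end{equation}
whenever \emph{one} of $\Phi,\Xi$ lies in the range of $\Pi_E$. There is no domain problem, since $\beta(F)$ and its adjoint preserve finite support and the right side of (\ref{comm}) is bounded for fixed $\eps$.

The projection $P$ is harmless at low energy:
\begin{equation}\label{overlap}
\|(1-P)a^\dagger(F)\Pi_E\|\to0 .
\end{equation}
Indeed, an overlapping set has at most two elements whose removal ends all overlaps. Thus $\|(1-P)a^\dagger(F)\Xi\|^2\leq2\sum_x|\Xi(x)|^2\sum_z|F(z)|^2$, where $z$ overlaps some block of $x$. The block $a$, of shape $\xi_a$, contributes at most $C\min(1,\eps+\eps|\xi_a|)$ to the inner sum. For a unit vector $\Xi=\Pi_E\Xi$, (\ref{coer}) and (\ref{apriori}) give
\begin{equation}\label{size}
\la\Xi,\min(1,\eps+\eps|\xi_a|)\,\Xi\ra\leq C_E\,(\eps+a^2\eps^2).
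\end{equation}
The sum over $a\leq M$ tends to zero. An overlap with a later block requires $y_M>-L$ or a packet shape with $|\xi|\geq1/\eps$, and both have vanishing weight. This proves (\ref{overlap}).

\medskip
{\it (vii)} The limit is identified by the argument which shows that a free Fermi gas without zero modes has a unique ground state \cite{BR}. Abbreviate $a(\iota f)$ by $a_f$ and put $T_t=e^{-t\sH}P$. Call a bounded family $\Phi_\eps\in\mathcal F$ \emph{tight} if
\[
\lim_{E\to\infty}\limsup_{\eps\to0}\|\Phi_\eps-\Pi_EP\Phi_\eps\|=0 .
\]
The ground states form a tight family, and $T_t$ preserves tightness. So do $a_f^\dagger$ and $a_f$. To see this, take a unit vector $\Xi=\Pi_E\Xi$ and $\Phi=\beta(F)\Xi$ in (\ref{almost}). This gives $\|\Phi\|_+^2\leq C+C\|\Phi\|_+$, so $\Phi$ has bounded energy. The same argument applies to the adjoint of $\beta(F)$. Together with (\ref{overlap}) this settles $f\in C_c^\infty$, and $f\in L^2$ follows from $\|a_f\|\leq\|f\|$.

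By (\ref{almost}), $\Pi_E([\sH,a_f^\dagger]-a^\dagger_{hf})\Pi_E\to0$ in norm for $f\in C_c^\infty$. This operator has norm at most $2E\|f\|+\|hf\|$, so the convergence extends to the domain of $h$. Let $f$ have compact spectral support with respect to $h$. Differentiate $\Pi_ET_{t-s}\,a^\dagger_{e^{-sh}f}\,T_s\Pi_E$ in $s$, integrate over $[0,t]$, and also take the adjoint. On every tight family this yields
\begin{equation}\label{inter}
\big(T_t\,a_f^\dagger-a^\dagger_{e^{-th}f}\,T_t\big)\Phi_\eps\to0,\qquad
\big(T_t\,a_f-a_{e^{th}f}\,T_t\big)\Phi_\eps\to0 .
\end{equation}
Since $T_t\Psi=\Psi$ and $\|T_t\|\leq1$, it follows that for every $t>0$
\[
\limsup_{\eps\to0}\|a_f^\dagger\Psi\|\leq\|e^{th}f\|,\qquad\limsup_{\eps\to0}\|a_f\Psi\|\leq\|e^{-th}f\| .
\]
Let $t\to\infty$ and use that $h$ has no kernel. By density, $a^\dagger_f\Psi\to0$ if $P_-f=f$, and $a_f\Psi\to0$ if $P_-f=0$. Hence $\Psi$ becomes the Fermi sea of $h$, and the anticommutation relations give Wick's rule in the limit.

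Let $N_f=a_f^\dagger a_f$ and $t_1\leq\ldots\leq t_k$, and let the $f_i$ belonging to equal times be orthogonal. Moving all transfer matrices to the right by (\ref{inter}), we find
\begin{equation}\label{wick}
\la\Psi,N_{f_1}T_{t_2-t_1}N_{f_2}\cdots T_{t_k-t_{k-1}}N_{f_k}\Psi\ra\to\det\big(\la f_i,K^{\rm Ai}_{t_i-t_j}f_j\ra\big)_{i,j\leq k}.
\end{equation}
The restriction to compact spectral support has been removed here, since the left side and all Wick contractions are continuous in $f_i\in L^2$, uniformly in $\eps$.

\medskip
{\it (viii)} It remains to pass from modes to positions. Let $\theta$ be a real step function supported in $(-L,L)$, and let $\Gamma_\theta$ be multiplication by $\exp(i\sum_{z\in\mathbf Y}\theta(\eps z_1))$. Divide $(-L,L)$ into cells of length at most $\delta$ on which $\theta$ takes constant values $\theta_\alpha$, and let $f_\alpha$ be their normalized indicators. Let $F_\alpha$ be $f_\alpha(\eps z_1)\varphi(\xi)$, normalized, so that $\|F_\alpha-\iota f_\alpha\|\to0$. Let $Q$ project onto the functions supported in $|\eps z_1|<L$ and orthogonal to all $F_\alpha$, and let $\mathcal N$ count the fermions in the range of $Q$. On the kernel of $\mathcal N$, $\Gamma_\theta$ agrees with the unitary operator
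\[
\Gamma^\delta_\theta=\prod_\alpha\big(1+(e^{i\theta_\alpha}-1)\,a^\dagger(F_\alpha)a(F_\alpha)\big).
\]
So $\|(\Gamma_\theta-\Gamma_\theta^\delta)\Phi\|^2\leq4\la\Phi,\mathcal N\Phi\ra$.

For $\Phi\in\ell^2(\Omega)$ one has $\la\Phi,\mathcal N\Phi\ra=\sum_x\|Q\sum_a(-1)^{a-1}\phi_{x,a}\|^2$. Here $\phi_{x,a}(z)$ is $\Phi$ evaluated on $x$ with $z$ inserted as the $a$-th block, and is zero if $z$ does not fit there. Poincar\'e's inequality in each cell and (\ref{coer}) give $Q\leq C(1+\delta/\eps)^2K_n$. Moreover $Q$ only sees the part of $\phi_{x,a}$ on which $y_a>-L$. For a unit vector $\Phi=\Pi_E\Phi$ the triangle inequality, (\ref{apriori}), and (\ref{tail}) therefore yield
\[
\la\Phi,\mathcal N\Phi\ra^{1/2}\leq C_{L,E}\sum_a\min\big((\eps+\delta)a,\,a^{-2}\big).
\]
Thus on any tight family $\Gamma_\theta$ may be replaced by $\Gamma_\theta^\delta$, with an error which vanishes as $\eps\to0$ and then $\delta\to0$.

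The joint characteristic function of the block counts at times $t_1<\ldots<t_k$ is $\la\Psi,\Gamma_{\theta_1}T_{t_2-t_1}\cdots\Gamma_{\theta_k}\Psi\ra$. We make the replacement from right to left, choosing each mesh after those to its right. At every stage the family acted upon is tight. By (\ref{wick}) the result converges to the Fredholm expansion of $\det(1+(e^{i\theta}-1)K^{\rm Ai})$ with the kernel averaged over cells. As the meshes shrink the averaging disappears, by continuity of the kernel and Hadamard's bound. So the counts in bounded intervals converge jointly to those of the Airy line ensemble. The tail bound on $y_1$ extends this to half-lines $(s,\infty)$, and hence to the top ledge of each block. By (\ref{size}) the other ledges of a block have the same limit. This proves (\ref{main}) for finitely many times.

For tightness of the paths we use the forward-backward decomposition of Lyons and Zheng \cite{LyZ}. Let $Y(t)=\eps x_i(t/D\eps^2)$ for $0\leq t\leq T$. Let $\mathcal M$ and $\widehat{\mathcal M}$ be the martingale parts of $Y$ and of its time reversal. By reversibility they have the same law and the drifts cancel in
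\[
Y(t)-Y(0)=\tfrac12\big(\mathcal M_t-\widehat{\mathcal M}_T+\widehat{\mathcal M}_{T-t}\big).
\]
The predictable quadratic variation of $\mathcal M$ grows at the rate $D^{-1}\sum_{x'}\Psi(x')/\Psi(x)$, summed over the at most two hops of ledge $i$. Under $\Psi^2$ this rate has second moment at most $4D^{-2}$. So the quadratic variations are H\"older continuous of order $1/2$ with tight constants. Locally square integrable martingales starting at $0$ are tight if their predictable quadratic variations are tight with continuous limits \cite[Thm.~VI.4.13]{JS}. The jumps have size $\eps$, so all limit paths are continuous. This completes (A).

\medskip
{\it (ix)} We finally compute the surface free energy. In this step $\eps=\rho/n$ denotes the density of bunches, and (\ref{free}) reads $e(\rho)-\mu\rho=(\pi^2/3+o(1))D\eps^3$.

For the upper bound fix $m$. The lowest Dirichlet eigenvalue of the domain $m>y_1>\ldots>y_m>0$ is $\sum_{j\leq m}(\pi j/m)^2$. So there is a normalized smooth $\psi$ with compact support in it and $\|\nabla\psi\|^2\leq\pi^2m/3+C$. Apply the construction (\ref{packet}) in each variable and truncate to $|\xi_a|\leq\eps^{-1/2}$. For small $\eps$ the bunches do not interact, and as in (\ref{taylor}) the energy is $D\eps^2(\|\nabla\psi\|^2+o(1))$. Place copies of this state side by side with period $\lfloor m/\eps\rfloor-1$. They do not interact either, and they leave room for the fewer than $nm$ remaining ledges. Letting $\eps\to0$ and then $m\to\infty$ gives the upper bound.

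For the lower bound put $\varpi=2\pi^2D\eps^3/3$. We claim that for each fixed $N$ and all sufficiently small $\eps$,
\begin{equation}\label{press}
K_N+\varpi\,(x_1-x_N)\geq D\eps^2\,(\pi^2N/n-C),
\end{equation}
with $C$ independent of $N$. By (\ref{stable}) we may assume $N=nm$ with $m\geq2$. Localize $\eps x_1$ and $\eps x_N$ to intervals of length $2$, at the cost $C\eps^2$. The ledges then lie in an interval of length $\Lambda/\eps$, with an integer $1\leq\Lambda\leq\eps(x_1-x_N)+4$. If $\Lambda>2m$ the second term in (\ref{press}) suffices. Otherwise it is enough to show, for normalized states in this interval, that
\begin{equation}\label{box}
\la\Phi,K_N\Phi\ra\geq D\eps^2\big(\pi^2(m-1)^3/3\Lambda^2-o(1)\big),
\end{equation}
because $(m-1)^3/3\Lambda^2+2\Lambda/3\geq m-1$.

We may assume that the left side of (\ref{box}) is $O(\eps^2)$. Let $d=\min_{a<m}d_{na}$. By (\ref{hardy}) and (\ref{stable}), $d^{-2}\leq CmK_N$. Use the partition $\zeta=\sin\omega_\nu(d)$, $\cos\omega_\nu(d)$ from (\ref{log}), with $\nu=\eps^{-1/4}$. Its cost is $o(1)d^{-2}$, so $\zeta K_N\zeta\leq(1+o(1))K_N$. Also $1-\zeta^2\leq\eps^{-1}d^{-2}$, so $\|\zeta\Phi\|\to1$. On the support of $\zeta$ the blocks neither interact nor touch. Antisymmetrizing $\zeta\Phi$ over the blocks thus gives a state of $m$ free fermions with one-particle Hamiltonian $K_n$ and the same energy. We may put $z_1$ on a ring of $\lceil\Lambda/\eps\rceil+2$ sites. By {\it (ii)} the lowest levels there are $D\eps^2((2\pi l/\Lambda)^2+o(1))$, $l\in\mathbb Z$. The $m$ smallest values of $l^2$ sum to at least $(m-1)^3/12$. This proves (\ref{box}), and hence (\ref{press}).

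Now take $N$ ledges on $L$ sites and fix a large $M$. Cut only in the windows $j\equiv j_0$ mod $M$. This produces at most $N/M+2$ groups, of at most $M+n$ ledges each, whose diameters add up to at most $L$. Averaged over $j_0$, the cost and the interaction between groups are at most $CS/M\leq CK_N/M$. Applying (\ref{press}) to each group,
\[
(1+C/M)\,K_N+\varpi L\geq D\eps^2\big(\pi^2N/n-C(N/M+2)\big).
\]
Let $L\to\infty$ with $N/L\to n\eps$, then $\eps\to0$, and then $M\to\infty$. This completes (B).

\medskip
We can now express the fluctuations through macroscopic quantities, with $\eps=(n/D\lambda)^{1/3}$ as before. By (A), for fixed $s$,
\[
\lim_{\lambda\to\infty}\eps^2\,\text{Var}\big(b(s/D\eps^2)-b(0)\big)=g(s).
\]
Since $g(s)\simeq2|s|$ for small $s$ \cite{PS}, the wandering coefficient is $\sigma^2=2D$. As in \cite{FPS}, the equilibrium shape is given by the Legendre transform of the surface free energy. The slope at distance $r$ from the facet edge thus minimizes the convex function $e(\rho)-\mu\rho-r\rho/\lambda$. By (B) it is asymptotic to $\gamma_{PT}\sqrt r$ as $r/\lambda\to0$, with
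\[
\gamma_{PT}=\frac{n^{3/2}}{\pi\sqrt{D\lambda}}=\frac n\pi\,\eps^{3/2}.
\]
Eliminating $\eps$ and $D$ gives the scaling form (\ref{form}). In particular
\begin{equation}\label{ratio}
\lim_{\lambda\to\infty}(\pi\gamma_{PT})^{4/3}\,\text{Var}\big(b(0)\big)=n^{4/3}\,\text{Var}\big(\mathcal A_1(0)\big)\approx0.8132\,n^{4/3}.
\end{equation}
This number does not involve $\sigma^2$, so no redefinition of the wandering coefficient can remove the factor $n^{4/3}$. The argument in \cite{FPS} uses the universal curvature jump of \cite{AAY}, in the form that the cubic coefficient of the free energy equals $\pi^2\sigma^2/6$. By (\ref{free}) this coefficient is $\pi^2\sigma^2/6n^3$.

For $u=0$ one has $n=1$, $\mu=-2$, and $D=1$. Then $\sigma^2=2$ and $\gamma_{PT}=1/\pi\sqrt\lambda$, in agreement with \cite{FPS}. For the pair interaction (\ref{pair}) with $n=2$, and for all nearby interactions, the variance at given crystal shape is larger by the factor $2^{4/3}\approx2.52$.

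In conclusion, for every stable finite range interaction in the TLK model the border ledge is the Airy process on the scale $\lambda^{1/3}$. Its amplitude is determined by the crystal shape together with one integer, which can be read off from (\ref{ratio}). Our proof does not cover the borderline interactions at which the bunch size changes, nor those for which $E_N/N$ has no minimizer. Elastic forces decaying as the inverse square of the distance also lie outside its scope.

\end{document}
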